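\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{data}[theorem]{Data}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\QQp}{\overline{\QQ}_p}
\newcommand{\ZZp}{\overline{\ZZ}_p}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
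\newcommand{\sO}{\mathcal{O}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fF}{\mathsf{F}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Bi-algebraic subspaces in any rank]{Bi-algebraic subspaces of moduli
spaces of local systems of any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the subvarieties of the moduli space of irreducible local systems
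on a smooth projective variety which are algebraic on both sides of the
Riemann--Hilbert correspondence are exactly the components of cohomological
jumping loci. Those containing a local system of geometric origin are Galois
stable for almost all $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a smooth connected projective variety over $\CC$ and let $r\ge 1$.
Denote by $M_B$ the moduli space of irreducible complex local systems of rank $r$
on $X(\CC)$, and by $M_\dR$ the moduli space of irreducible integrable
connections of rank $r$. The Riemann--Hilbert correspondence is a biholomorphic
map between the two, which we use to identify their complex points. A subset is
{\em bi-algebraic} if it is Zariski closed in both $M_B$ and $M_\dR$. The
irreducible components of a bi-algebraic set are bi-algebraic, and so is the
closure of a set which is constructible on both sides, because components and
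closures can be formed analytically.

Cohomology provides examples. For a bounded constructible complex
$\sF\in D^b_c(X^n,\CC)$ on a power of $X$ and for $i,j\in\ZZ$, the {\em jumping
locus}
\[
\Sigma^i(\sF,j)=\{L\in M_B \mid \dim H^i(X^n,\sF\otimes L^{\boxtimes n})>j\}
\]
can be computed on either side, so it is bi-algebraic. The purpose of this
article is to show that this construction accounts for all bi-algebraic sets.

\smallskip

For $r=1$ these sets are classified by Simpson \cite[Thm.~3.1(c)]{Sim93}, see
also \cite{Sch15} and \cite{PT26}. The irreducible ones are the translates of
character varieties of quotients of the Albanese variety. Esnault and Kerz
\cite{EK20} find the same structure for closed sets which are stable under an
arithmetic Galois action. They note that no analog of their theorem has even been
conjectured for $r>1$, and they ask in \cite[Question~9.1]{EK20} whether Galois
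stability is independent of $p$ and implies bi-algebraicity.

For $r>1$ there is no group law on $M_B$. It is known that geometric
constructions produce bi-algebraic sets (\cite{Sim93}, \cite{BW20}), and there
are structure theorems for absolute sets of rigid local systems \cite{BLW21} and
for jumping loci in rank two \cite{Tra26}. A heuristic definition of motivic
subvarieties by means of the geometric Langlands correspondence is proposed in
\cite{Inv26}. We know of no earlier result which gives a geometric description of
an arbitrary bi-algebraic set in some rank $r>1$.

\begin{theorem}\label{thm:main}
There is an integer $n\ge1$, depending only on $X$ and $r$, such that for an
irreducible Zariski closed subset $S\subset M_B$ the following are equivalent:
\begin{itemize}
\item[1)] $S$ is bi-algebraic;
\item[2)] $S$ is an irreducible component of $\Sigma^i(\sF,j)$ for some
$\sF\in D^b_c(X^n,\CC)$ and $i,j\in\ZZ$.
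\end{itemize}
If $X$ is a curve of genus $g\ge 1$, one can take $n=r^2(2g-2)+1$.
\end{theorem}

Every point is bi-algebraic, so $\sF$ cannot be of geometric origin in general.
This corresponds to the arbitrary translation in Simpson's theorem.
Proposition~\ref{prop:exact} gives a cohomological condition which cuts out $S$
exactly, with no extra components.

The proof goes through a criterion for bi-algebraicity in which monodromy does
not appear. Let $X$ be a curve of genus $g\ge1$. Let $R_\dR$ be the moduli scheme
of all connections of rank $r$ with a frame at a fixed point, and let $\sE$ be
the universal connection. A {\em tautological bundle} on $R_\dR$ is a finite
tensor product of bundles $\sE_x$ and $\sE_x^\vee$ for varying $x\in X(\CC)$.

\begin{theorem}\label{thm:finite}
Let $X$ be a curve of genus $g\ge 1$, let $S\subset M_\dR$ be irreducible and
Zariski closed, and let $\sS\subset R_\dR$ be the closure of its preimage. Then
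$S$ is bi-algebraic if and only if $H^*(\sS,\sV)^{\GL_r}$ is finite dimensional
for every tautological bundle $\sV$.
\end{theorem}

We now turn to Galois actions. The dimension of $X$ is again arbitrary. Suppose
that $X$ and a base point are defined over a finitely generated field
$F\subset\CC$ with absolute Galois group $G$. For an isomorphism
$\iota:\CC\xrightarrow{\simeq}\QQp$ and a subset $S\subset M_B$, let $S_\iota$ be
the set of $L\in S$ such that $\iota L$ comes from a continuous representation of
$\pi_1^{\text{\rm\'et}}(X_{\overline F})$. The group $G$ acts on $(M_B)_\iota$.
A point with finite orbit is called {\em arithmetic}.

\begin{theorem}\label{thm:galois}
Let $S\subset M_B$ be irreducible and bi-algebraic. There is a finitely generated
subring $A\subset\CC$ such that for every $p$ and $\iota$ with
$\iota(A)\subset\ZZp$ the set $S_\iota$ is non-empty, and
\begin{itemize}
\item[1)] for each $\sigma\in G$ there is a bi-algebraic set $S^\sigma$ with
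$\sigma(S_\iota)=(S^\sigma)_\iota$;
\item[2)] if $S_\iota$ contains one arithmetic point, then it is stabilized by an
open subgroup of $G$.
\end{itemize}
\end{theorem}

Such isomorphisms $\iota$ exist for all but finitely many $p$. The next statement
extends to any rank the Galois stability of torsion translates of motivic
subtori.

\begin{corollary}\label{cor:geom}
Let $S\subset M_B$ be irreducible and bi-algebraic, and assume that it contains a
local system of geometric origin. Then $S$ is defined over $\overline\QQ$ in
$M_B$. For all but finitely many $p$ and for every $\iota$, the set $S_\iota$ is
stabilized by an open subgroup of $G$.
\end{corollary}

So for these sets the question of Esnault and Kerz on independence of $p$ has a
positive answer, up to finitely many primes. We do not prove that Galois stable
sets are bi-algebraic, see Section~\ref{sec:rmks}.

\smallskip

Let us outline the argument for a curve. A sequence of points of $S$ which goes
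to infinity defines a local system over Robinson's field of asymptotic numbers.
This is a field of Hahn series, so it has many automorphisms, and they preserve
the Betti equations of $S$. We show that they act on connections as twists by
rank one local systems on the spectral curve, up to negligible errors
(Sections~\ref{sec:ana}--\ref{sec:twist}). Thus the degeneration of $S$ to Higgs
bundles is invariant under a large group in each Hitchin fibre, however singular
the spectral curve is. This bounds the support of a Fourier--Mukai transform
(Section~\ref{sec:fibres}). The bound says that a certain module over a
deformation quantization is holonomic, and a theorem of Kashiwara and Schapira
then yields the finiteness in Theorem~\ref{thm:finite} (Section~\ref{sec:fin}).
By this finiteness the direct image of $(\sE^\vee)^{\boxtimes n}$ from
$\sS\times X^n$ to $X^n$ is a limit of holonomic $\sD$-modules, from which we
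recover $S$ (Section~\ref{sec:jump}). The Galois action is treated in
Section~\ref{sec:galois}.

Several ideas are borrowed. The passage from the WKB problem to non-archimedean
geometry by an ultralimit is due to Katzarkov, Noll, Pandit and Simpson
\cite{KNPS15}. The support estimate follows the pattern of Arinkin's argument for
compactified Jacobians \cite{Ari11} and of Ng\^o's support inequality
\cite{Ngo10}. The functors of Section~\ref{sec:jump} come from the geometric
Langlands program \cite{Gai15}, the vanishing of symmetric powers used there is
Deligne's (see \cite{Dri83}), and its role is that of the orthogonality relations
of \cite{Ari01} and \cite{Lys}. The geometric Langlands correspondence itself is
not used.

\section{Some asymptotic analysis}\label{sec:ana}

\begin{data}\label{data:ode}
In this section we are given real numbers $t_k\to+\infty$, and holomorphic
$r\times r$ matrices $A_k$ on a disc around $0$ which converge uniformly to a
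matrix $A$.
\end{data}

Let $\Psi_k$ be the solution of $\Psi'=t_kA_k\Psi$ with $\Psi_k(0)=1$. The
distinct eigenvalues $\alpha_i(z)$ of $A$ are convergent Puiseux series. We
shrink the disc so that they do not meet outside $0$. Let $\Pi_i(z)$ be the
projector onto the generalized eigenspace of $\alpha_i(z)$, and put
$q_i(z)=\re\int_0^z\alpha_i$.

The following is a variant of classical block diagonalization, see
\cite[Ch.~VII]{Was65}. The point is that the sectors reach the origin.

\begin{lemma}\label{lem:sector}
Around each direction there is an open sector $\Omega$ with vertex $0$, and for
large $k$ there is a decomposition $1=\sum_i\varpi_{i,k}$ into orthogonal
idempotent constant matrices, such that
\begin{itemize}
\item[1)] $\Pi_{i,k}:=\Psi_k\varpi_{i,k}\Psi_k^{-1}$ converges to $\Pi_i$ locally
uniformly on $\Omega$;
\item[2)] $\|\varpi_{i,k}\|\le e^{o(t_k)}$, and for each $z\in\Omega$ we have
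$\|\Psi_k(z)v\|=e^{t_kq_i(z)+o(t_k)}\|v\|$ uniformly for $v$ in the image of
$\varpi_{i,k}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $w=\log z$. For $i\ne j$ we have
$z(\alpha_i-\alpha_j)=c_{ij}e^{m_{ij}w}(1+o(1))$ as $z\to0$, with $c_{ij}\neq0$
and $m_{ij}>0$. Let $\theta$ be the argument of the given direction. Choose
$\kappa\in\CC\smallsetminus\RR$ with
$\re(\kappa c_{ij}e^{\sqrt{-1}\,m_{ij}\theta})\ne0$ for all $i\neq j$, and
consider in the $w$-plane the parallelograms
\[
P_T=\{w_0-u+\kappa v\mid 0\le u\le T,\ |v|\le\delta\},\qquad
\operatorname{Im}w_0=\theta .
\]
Take $\delta$ small and general, and then $\re w_0\ll0$. Then, for all $T$, the
function $\partial_v(q_i-q_j)$ has no zero on $P_T$, and $\partial_u(q_i-q_j)$
has no zero on the sides $v=\pm\delta$. The union of the $P_T$ contains the
required sector $\Omega$.

For each pair $(i,j)$ there is a corner of $P_T$ from which any point is reached
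by a path on which $q_i-q_j$ has negative derivative: first follow one of the
sides $v=\pm\delta$, then keep $u$ constant. Integration from this corner solves
$x'=t(\alpha_i-\alpha_j)x+tf$ by an operator $x=I_{ij}(f)$ on the functions which
are continuous on $P_T$ and holomorphic inside. Its norm is bounded by a constant
which depends on $T$ but not on $t>0$.

Fix $T$ and $\eta>0$. Near $P_T$ choose a holomorphic frame adapted to the
generalized eigenspaces in which $A$ is triangular. After rescaling the basis
vectors by constants, the nilpotent part of $A$ has norm at most $\eta$. In this
frame the system reads $\Psi'=t_k(\Delta+R_k)\Psi$, where $\Delta$ is diagonal
with entries $\alpha_i$, where $\|R_k\|\le2\eta$ for large $k$, and where the
off-diagonal blocks of $R_k$ tend to $0$. Let the subscripts $d$ and $o$ denote
the diagonal and off-diagonal blocks. If $\eta$ is small in terms of $T$, the
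contraction principle solves
\[
\Xi=I\big((R_k+R_k\Xi)_o-\Xi\,(R_k+R_k\Xi)_d\big),\qquad I=(I_{ij}),
\]
by an off-diagonal matrix $\Xi$ which tends to $0$ with $(R_k)_o$. The gauge
transformation $1+\Xi$ turns the system into the block diagonal one with matrix
$t_k(\Delta+(R_k+R_k\Xi)_d)$. This gives horizontal idempotents which converge to
$\Pi_i$ on $P_T$. By Gronwall's inequality, for a non-zero solution $y$ in the
$i$-th block, $\log\|y\|-t_kq_i$ varies on $P_T$ by at most
$O_T(\eta t_k)+O_{T,\eta}(1)$.

Let $z_T$ be a corner with $u=T$. Then $q_i(z_T)=O(|z_T|)$ and
$\|\Psi_k(z_T)^{\pm1}\|\le e^{O(|z_T|)t_k}$, with constants independent of
$T,\eta,k$. Given $\varepsilon>0$, choose first $T>1/\varepsilon$ large and then
$\eta$ small. For all large $k$ we obtain 1) on $P_T$ with error at most
$\varepsilon$, and 2) on $P_T$ with the terms $o(t_k)$ bounded by
$\varepsilon t_k$. It remains to let $\varepsilon$ tend to $0$ slowly enough with
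$k$.
\end{proof}

Fix a non-principal ultrafilter on the set of indices $k$. The words {\em almost
all $k$} refer to it. In the ultrapower ${}^*\CC$, the sequences with
$|a_k|\le e^{Ct_k}$ for some $C$ form a valuation ring. Its residue field $K$ is
{\em Robinson's field}. A maximal subfield of this valuation ring containing
$\CC$ maps onto $K$, so the quotient map has a section
\[
\varsigma:K\to{}^*\CC
\]
which is a homomorphism of $\CC$-algebras.

The field $K$ has the non-archimedean absolute value given by
$\log|a|=\lim t_k^{-1}\log|a_k|$. Let $K^\circ$ be its valuation ring. We write
$\equiv$ for congruence modulo the maximal ideal of $K^\circ$. For $c\in\RR$ let
$e^{ct}\in K$ be the class of $(e^{ct_k})$. The field $K$ is algebraically closed
and spherically complete. Hence it is a field of Hahn series
$\sum_c a_ce^{ct}$ over a coefficient field containing $\CC$, see \cite{Kap42} and
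\cite{TW04}. So each homomorphism of abstract groups $\psi:\RR\to\CC^\times$
defines a $\CC$-linear automorphism $\sigma_\psi$ of $K$ with
\[
\sigma_\psi(e^{ct})=\psi(c)e^{ct},\qquad
\sigma_\psi(a)\equiv a\quad\text{for }a\in K^\circ .
\]
The sequences above define matrices over $K$, which we denote by $\Psi(z)$,
$\varpi_i$ and $\Pi_{i,\bullet}(z)$.

\begin{proposition}\label{prop:hahn}
Fix $\psi$. Some punctured disc around $0$ is covered by finitely many sectors as
in Lemma~\ref{lem:sector}, at each point $z$ of which
$\sigma_\psi(\Psi(z))\Psi(z)^{-1}$ lies in $\GL_r(K^\circ)$ and
\[
\sigma_\psi(\Psi(z))\,\Psi(z)^{-1}\equiv\sum_i\psi(q_i(z))\,\Pi_{i,\bullet}(z).
\]
\end{proposition}

\begin{proof}
Consider one sector, and put $\Theta=\sum_ie^{q_i(z)t}\varpi_i$. By
Lemma~\ref{lem:sector} the $\varpi_i$ have entries in $K^\circ$, and
$\Psi(z)=U\Theta$ with $U\in\GL_r(K^\circ)$. There is $c>0$, independent of $z$,
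with $|\sigma_\psi(\varpi_i)-\varpi_i|\le e^{-c}$ for all $i$. Shrink the sector
so that $|q_i-q_j|<c$ on it. Then
\[
\sigma_\psi(\Theta)\Theta^{-1}
=\sum_{i,j}\psi(q_i)e^{(q_i-q_j)t}\sigma_\psi(\varpi_i)\varpi_j
\equiv\sum_i\psi(q_i)\varpi_i .
\]
We conclude since $\sigma_\psi(U)\equiv U$ and
$U\varpi_iU^{-1}=\Pi_{i,\bullet}(z)$. Finitely many sectors suffice because the
circle of directions is compact.
\end{proof}

\section{The Hodge moduli space}\label{sec:hodge}

From here to the end of Section~\ref{sec:fin}, $X$ is a curve of genus $g\ge1$
with a base point $x_0$. We recall some results of Simpson \cite{Sim94},
\cite[\S\S 4, 10, 11]{Sim97}, see also \cite{dCZ22}.

A {\em $\lambda$-connection} on a bundle $E$ is a map $D:E\to E\otimes\Omega^1_X$
with $D(fe)=\lambda e\,df+fDe$. The semistable $\lambda$-connections of rank $r$
and degree $0$ with a frame at $x_0$ have a fine moduli scheme
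$\lambda:R_\Hod\to\mathbb A^1$. We denote its universal object again by $\sE$.
The group $\GL_r$ acts on the frame, with a quasi-projective good quotient
$M_\Hod$, and $\Gm$ acts by scaling $D$. The fibre of $R_\Hod$ over $1$ is
$R_\dR$, which is biholomorphic to $R_B=\Hom(\pi_1(X,x_0),\GL_r)$. The fibre of
$M_\Hod$ over $0$ parametrizes Higgs bundles, and it has the proper Hitchin map
\[
h:M_{\Hod,0}\to\sA=\bigoplus_{i=1}^rH^0(X,(\Omega^1_X)^{\otimes i}),
\qquad N:=\dim\sA .
\]
Every $\Gm$-orbit in $M_\Hod$ has a limit at $0$, and
$M_\Hod\smallsetminus h^{-1}(0)$ has a good quotient by $\Gm$ which is proper over
$\CC$.

For $b\in\sA$ let $\nu:C_b\to X$ be the reduced spectral curve in $T^*X$, and let
$\widetilde C_b$ be its normalization. The Liouville form $\vartheta$ has
continuous local primitives on $C_b$, so it has a period map
$\per_b:H_1(C_b,\ZZ)\to\CC$. Put
\[
T_b=\Hom(\per_b(H_1(C_b,\ZZ)),\CC^\times),\qquad
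\rho(b)=\operatorname{rank}\per_b(H_1(\widetilde C_b,\ZZ)).
\]
We regard $T_b$ as a torus of rank one local systems on $C_b$.

\begin{lemma}\label{lem:periods}
The set of $b\in\sA$ with $\rho(b)<2k$ is contained in a countable union of
locally closed analytic subsets of dimension $<k$.
\end{lemma}

\begin{proof}
Stratify $\sA$ by smooth subvarieties over which the $\widetilde C_b$ form smooth
proper families. On a small ball in a stratum, $b\mapsto[\vartheta]$ is a
holomorphic map to the fixed space $H^1(\widetilde C_b,\CC)$. Its derivative along
a tangent vector $v$ is the class of the holomorphic form obtained by contracting
$d\vartheta$ with a lift of $v$. If this form vanishes, then the sheets of $C_b$
are stationary to first order, so $v=0$. Thus the map is an immersion whose
derivative takes values in $H^{1,0}(\widetilde C_b)$.

If $\rho(b)<2k$, then $[\vartheta]\in H_\CC$ for a rational subspace $H$ of
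dimension $<2k$. As $H_\CC$ is stable under conjugation,
$\dim (H_\CC\cap H^{1,0})<k$. So the preimage of $H_\CC$ has dimension $<k$, and
there are countably many $H$.
\end{proof}

We next define twists. Let $(E,D)$ be a point of $R_\Hod$ with values in a finite
local $\CC$-algebra $\Lambda$, and assume that its closed fibre is a Higgs bundle
$(E_0,\phi)$ with Hitchin image $b$. A decomposition of $\nu^{-1}(U)$ into
disjoint open pieces decomposes $(E_0,\phi)|_U$. This lifts uniquely to a
$D$-stable decomposition of $E|_U$. Indeed, along a small extension of $\Lambda$
the obstruction and the ambiguity lie in the cokernel and the kernel of
$\mathrm{ad}(\phi)$ on the off-diagonal blocks, where it is invertible. Thus
$(E^\an,D)$ is a module over $\nu_*\CC$. For a rank one local system $\chi$ on
$C_b$ we define the {\em twist}
\[
(E,D)\otimes\chi=(E^\an,D)\otimes_{\nu_*\CC}\nu_*\chi .
\]
It is algebraic by GAGA. It is semistable of degree $0$, since twisting is a
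bijection on $\phi$-stable subsheaves which preserves rank and degree. A
trivialization of $\chi$ on $\nu^{-1}(x_0)$ gives it a frame.

We also need that the moduli point depends holomorphically on gluing data, even
when the cocycle condition holds only approximately. Fix a finite cover of $X$ by
coordinate discs $U_a$. Let $\mathcal B$ be the Banach space of tuples
$c=(\lambda,A_a,g_{aa'})$, where $\lambda\in\CC$ and where $A_a$, $g_{aa'}$ are
bounded holomorphic matrices on $U_a$ and $U_a\cap U_{a'}$. We call $c$ a {\em
gluing datum} if $(g_{aa'})$ is a cocycle which intertwines the operators
$\lambda\partial-A_a$. It then defines a $\lambda$-connection $[c]$, which we
frame by means of a fixed disc containing $x_0$.

\begin{lemma}\label{lem:coord}
Let $c_0$ be a gluing datum for a point of $R_\Hod$, given by trivializations
which extend beyond the closures of the $U_a$. Let $f$ be a regular function near
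$[c_0]$. There is a holomorphic function $\tilde f$ near $c_0$ in $\mathcal B$
such that $\tilde f(c)=f([c])$ for all gluing data $c$ near $c_0$, and for all
gluing data over finite local $\CC$-algebras which reduce to $c_0$.
\end{lemma}

\begin{proof}
Let $E_c$ be the bundle of a gluing datum $c$. Fix a point $x_\infty\neq x_0$ and
$m\gg0$. For any $c\in\mathcal B$ let $d_c:C^0\to C^1$ be the \v Cech differential
formed with $(g_{aa'})$ and the cocycle of $\sO(mx_\infty)$, acting on square
integrable holomorphic cochains. It depends holomorphically on $c$. By Montel's
theorem $d_{c_0}$ has closed range. Let $\pi$ be the orthogonal projection onto
this range. For $c$ near $c_0$ the operator $\pi d_c$ is surjective, and its
kernel has a basis $e_1(c),\dots,e_M(c)$ depending holomorphically on $c$, where
$M=h^0(E_{c_0}(mx_\infty))$. If $c$ is a gluing datum, then
$\ker d_c\subset\ker\pi d_c$ is an equality by Riemann--Roch. So the $e_j(c)$ are
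a basis of $H^0(E_c(mx_\infty))$, and they generate $E_c(mx_\infty)$. The same
holds over finite local algebras, by comparison of lengths.

Choose many points $x_l\ne x_\infty$, among them $x_0$. Let $Q$ be the moduli
scheme of $\lambda$-connections with such a basis and with frames at the $x_l$.
The vectors $e_j(x_l)$ determine, as a kernel of constant rank, the point of the
Grassmannian in Grothendieck's embedding of the Quot scheme. On a given bundle,
$D$ is determined linearly by $\lambda$ and the vectors $(De_j)(x_l)$. So
$\lambda$ and all these vectors embed $Q$ as a locally closed subscheme of an
affine space. They are holomorphic functions of $c\in\mathcal B$. Pull back $f$ to
the semistable locus of $Q$, extend it locally to the affine space, and
substitute these functions.
\end{proof}

\section{Twists of bi-algebraic subsets}\label{sec:twist}

\begin{data}\label{data:S}
In this section and the next two we fix an irreducible bi-algebraic set $S$. We
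let $\sS\subset R_\dR$ be the closure of its preimage, and $\sY\subset R_\Hod$ the
closure of $\Gm\cdot\sS$, both with their reduced structure. We let
$Y\subset M_\Hod$ be the quotient of $\sY$ by $\GL_r$.
\end{data}

The set $\sS$ is also Zariski closed in $R_B$. The schemes $\sY$ and $Y$ are flat
over $\mathbb A^1$. Their scheme theoretic fibres over $0$ are denoted by $\sY_0$
and $Y_0$.

\begin{proposition}\label{prop:inv}
Let $(E,D)$ be a point of $\sY$ with values in a finite local $\CC$-algebra, whose
closed point $y$ lies in $\sY_0$ and has Hitchin image $b$. For $\chi\in T_b$ the
twist $(E,D)\otimes\chi$ is a point of $\sY$.
\end{proposition}

As $\sY$ is $\GL_r$-invariant, the choice of the frame does not matter.

\begin{proof}
After applying a general element of $\Gm$ we may assume that the real part is
injective on the group of periods of $C_b$. Then $\chi=\psi\circ\re\circ\per_b$
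for some $\psi:\RR\to\CC^\times$. We write $\sigma=\sigma_\psi$.

Let $\widehat O$ be the complete local ring of $\sY$ at $y$, and let $f$ be a
function near $y\otimes\chi$ which vanishes on $\sY$. Evaluating $f$ on the twists
over the Artinian quotients of $\widehat O$ gives an element
$f_\chi\in\widehat O$. We have to show $f_\chi=0$. The ring $\widehat O$ is
reduced and $\lambda$ is not a zero divisor in it. So if $f_\chi\ne0$, there is a
formal arc on which $\lambda f_\chi\neq0$, and by Artin approximation there is a
convergent one. It therefore suffices to prove the following. If
$s:(\CC,0)\to(\sY,y)$ is a holomorphic arc with $\lambda(s(\mu))=\mu^e$, then for
every $m\geq 1$ the twist of $s$ modulo $\mu^m$ lies in $\sY$.

\smallskip

{\em Step 1}: gluing data for the twist.\\
Put $\mu_k=1/k$ and $t_k=k^e$. Near any point of $X$, a trivialization of the
family $s(\mu)$ puts us in the situation of Data~\ref{data:ode}, and
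Proposition~\ref{prop:hahn} provides a disc around this point. Cover $X$ by
finitely many such discs $U_a$, with distinct centres $z_a$ and simply connected
intersections, such that $\nu$ is \'etale over $U_a\smallsetminus\{z_a\}$. Let
$(\mu^e,A_a(\mu),g_{aa'}(\mu))$ be the gluing datum of $s(\mu)$. We apply
Lemma~\ref{lem:coord} on a slightly smaller cover.

Let $q^a$ be the primitive of $-\re\vartheta$ on $\nu^{-1}(U_a)$ which vanishes
over $z_a$. Its branches $q^a_i$ are the functions $q_i$ of
Section~\ref{sec:ana}. The locally constant cocycle $q^{a'}-q^a$ represents
$\re\circ\per_b$, up to a sign fixed by conventions which we absorb in $\psi$. So
the numbers $\chi^i_{aa'}=\psi(q_i^{a'}-q_i^a)$ form a cocycle for $\chi$, where
$i$ runs through the sheets over $U_a\cap U_{a'}$. Let $\Pi_i^{(m)}(\mu)$ be the
polynomial in $\mu$ of degree $<m$ which lifts the $D$-stable idempotent of the
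$i$-th sheet over $\CC[\mu]/(\mu^m)$, written in the trivialization on $U_a$. Then
\[
c(\mu)=\Big(\mu^e,\ A_a(\mu),\
\sum_i\chi^i_{aa'}\,\Pi^{(m)}_i(\mu)\,g_{aa'}(\mu)\Big)
\]
is a holomorphic curve in $\mathcal B$. Modulo $\mu^m$ it is a gluing datum for
the twist.

Let $\Pi_{i,k}$ be any sequence of horizontal idempotents for $s(\mu_k)$ on an
open subset of $U_a\cap U_{a'}$ which converges locally uniformly to the spectral
projector $\Pi_i$. We claim that locally uniformly
\begin{equation}\label{eq:proj}
\Pi_{i,k}=\Pi_i^{(m)}(\mu_k)+O(\mu_k^m).
\end{equation}
The difference $\delta$ tends to $0$ and satisfies
\[
[A_a,\delta]=\mu_k^e\,\delta'+O(\mu_k^m),\qquad
\Pi_i^{(m)}\delta+\delta\,\Pi_i^{(m)}-\delta=-\delta^2+O(\mu_k^m).
\]
The linear map
$\delta\mapsto([A_a(0),\delta],\,\Pi_i\delta+\delta\Pi_i-\delta)$ is injective.
Hence $\|\delta\|\le C(\mu_k^e\|\delta'\|+\mu_k^m)$ for large $k$, and repeated use
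of Cauchy's estimate gives \eqref{eq:proj}.

\smallskip

{\em Step 2}: conjugating the monodromy.\\
Let $\Psi_{a,k}$ be the fundamental matrix of $s(\mu_k)$ on $U_a$, normalized at
$z_a$. The constant matrices $n_{aa'}=\Psi_a^{-1}g_{aa'}\Psi_{a'}$ form a cocycle
for the local system of $s(\mu_k)$. They and their inverses grow at most like
$e^{Ct_k}$, so they define a cocycle over $K$. Put
$n'_{aa'}=\varsigma(\sigma(n_{aa'}))$. Since $\varsigma\circ\sigma$ is a
homomorphism of $\CC$-algebras and $\sS$ is Zariski closed in $R_B$, the
components $n'_{aa',k}$ form, for almost all $k$, a cocycle whose monodromy lies
in $\sS$. Thus
\[
c'_k=\big(\mu_k^e,\ A_a(\mu_k),\ g'_{aa',k}\big),\qquad
g'_{aa',k}=\Psi_{a,k}\,n'_{aa',k}\,\Psi_{a',k}^{-1},
\]
is a gluing datum for a point of $\sY$.

\smallskip

{\em Step 3}: comparison.\\
Let $z\in U_a\cap U_{a'}$ be different from the centres. By
Proposition~\ref{prop:hahn} we have at $z$, over $K$,
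\begin{align*}
g'_{aa'}&=\Psi_a\,\sigma(\Psi_a)^{-1}\cdot\sigma(g_{aa'})\cdot
\sigma(\Psi_{a'})\,\Psi_{a'}^{-1}\\
&\equiv\Big(\sum_i\psi(-q^a_i(z))\,\Pi^a_{i,\bullet}\Big)\,g_{aa'}\,
\Big(\sum_i\psi(q^{a'}_i(z))\,\Pi^{a'}_{i,\bullet}\Big).
\end{align*}
If we keep the scalar coefficients fixed, both sides are horizontal homomorphisms
near $z$. Their difference is $O(e^{-ct_k})$ at $z$ for some $c>0$. By Gronwall's
inequality it is $O(e^{-ct_k/2})$ on a neighbourhood of $z$. Together with
\eqref{eq:proj} this shows that $c'_k-c(\mu_k)$ is $O(\mu_k^m)$ near $z$, for
almost all $k$. By the maximum principle the same holds near the centres, and by
compactness it holds in $\mathcal B$.

Let $f$ vanish on $\sY$ and let $\tilde f$ be as in Lemma~\ref{lem:coord} for
$c_0=c(0)$. Then $\tilde f(c'_k)=0$, so $\tilde f(c(\mu_k))=O(\mu_k^m)$ for
infinitely many $k$. Hence the holomorphic function $\tilde f(c(\mu))$ vanishes
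modulo $\mu^m$. This means that the twist lies in $\sY$.
\end{proof}

\section{Line bundles on Hitchin fibres}\label{sec:fibres}

Fix a tautological bundle $\sV$, formed with points $x_1,\dots,x_l$. It extends to
a $\GL_r\times\Gm$-equivariant bundle on $\sY$. Let $\sG$ be the sheaf of
$\GL_r$-invariants in its direct image to $Y$. It is coherent, $\Gm$-equivariant
and without $\lambda$-torsion. Put $\sG_0=\sG/\lambda\sG$.

Choose a finite affine cover $Y=\bigcup Y^\alpha$ and extensions
$h^\alpha:Y^\alpha\to\sA$ of the Hitchin map of $Y_0$. Then
$e^{\alpha\beta}=(h^\alpha-h^\beta)/\lambda$ is a cocycle of regular $\sA$-valued
functions. It defines a linear map
\[
\epsilon:\sA^*\to H^1(Y_0,\sO).
\]
Let $\sL$ be the holomorphic line bundle on $Y\times\sA^*$ with transition
functions $\exp\langle\xi,e^{\alpha\beta}\rangle$, where $\xi\in\sA^*$. Its
restriction to $Y_0\times\{\xi\}$ is $\sL_\xi=\exp\epsilon(\xi)$. By Grauert's
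theorem $R(h\times1)_*(\sG_0\otimes\sL)$ is a coherent analytic complex on
$\sA\times\sA^*$. Let $Z$ be its support.

\begin{proposition}\label{prop:support}
We have $\dim Z\le N$.
\end{proposition}

For $b\in\sA$ and $m\geq 1$ put $B_m=\Spec\sO_\sA/\mathfrak m_b^m$.

\begin{lemma}\label{lem:group}
Let $\fF$ be a connected component of $Y_0\times_\sA B_m$ and let $f\in\fF$ be a
closed point. There is a connected commutative algebraic group $\bG$ acting on
$\fF$ such that
\begin{itemize}
\item[1)] $\sG|_\fF$ is $\bG$-equivariant;
\item[2)] if $\overline\bG$ is a smooth compactification on which the orbit map of
$f$ extends to $o:\overline\bG\to\fF$, then
$o^*\epsilon:\sA^*\to H^1(\overline\bG,\sO)$ has rank at least $\rho(b)/2$.
\end{itemize}
In particular $\dim\fF\ge\rho(b)/2$.
\end{lemma}

\begin{proof}
Let $C\subset T^*X\times B_m$ be the spectral scheme. It is a projective scheme
over $\CC$ with underlying space $C_b$. Let $C'\subset C$ be the preimage of the
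set $\{x_0,\dots,x_l\}$. The direct image of $\sO_C$ to $X$ is a sum of
non-positive powers of $\Omega^1_X$, so $H^0(\sO_C)\to H^0(\sO_{C'})$ is
injective. Hence the line bundles on $C$ with a trivialization on $C'$ have a fine
moduli group \cite[Ch.~8]{BLR90}. Let $\mathbf P$ be its identity component. It
acts on $R_{\Hod,0}\times_\sA B_m$ by tensor product on spectral sheaves. The
action commutes with $\GL_r$, and the trivialization on $C'$ makes the bundles
$\sE_{x_j}$ equivariant. Let $\bG\subset\mathbf P$ be the identity component of
the stabilizer of the closed subscheme $\sY_0\times_\sA B_m$. Taking
$\GL_r$-invariants, which is exact, gives the action on $\fF$ and proves 1).

Let $\widetilde T_b$ be the group of $\chi\in T_b$ with a basis of the stalk at
each point of $C'$. It is an extension of $T_b$ by a torus. By
Proposition~\ref{prop:inv}, the map $\chi\mapsto\sO_C\otimes\chi$ sends it
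continuously into $\bG$.

Let $\gamma$ be a loop in the part of $C_b$ which is \'etale over $X$. The classes
of such loops generate $H_1(\widetilde C_b,\ZZ)$. For $b'$ in a small
neighbourhood $U$ of $b$, let $a_\gamma(b')$ be the integral along $\gamma$ of the
sum of the eigenvalues which are close to the sheet of $\gamma$. On the open part
of $\sY^\an$ modulo $\lambda^2$ lying over $U$, these eigenvalues define as in
Section~\ref{sec:hodge} a $D$-stable summand $\sE_\gamma$ of $\sE$ along $\gamma$,
of some rank $m_\gamma>0$. Locally on $\sY$, trivialize $\det\sE_\gamma$ along
$\gamma$, and let $\tilde a_\gamma$ be the integral of its connection form. This
function lifts $a_\gamma\circ h$. It depends only on the homotopy class of the
trivialization, and a change of winding number $1$ changes it by
$2\pi\sqrt{-1}\,\lambda$. By flatness over $\mathbb A^1$ we can form
\[
u^\alpha=(a_\gamma\circ h^\alpha-\tilde a_\gamma)/\lambda ,
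\]
a function on the part of $\sY_0$ over $Y^\alpha$ and $U$, well defined modulo
$2\pi\sqrt{-1}\,\ZZ$. Its exponential is $\GL_r$-invariant. So it descends to
$Y_0$, which is also a quotient in the analytic category \cite[II, \S5]{Sim94}.
Put $\xi_\gamma=d_ba_\gamma\in\sA^*$. On $\fF_{\rm red}$ we have
\[
u^\alpha-u^\beta=\langle\xi_\gamma,e^{\alpha\beta}\rangle
\quad\text{modulo }2\pi\sqrt{-1}\,\ZZ .
\]
The local systems of branches $(u^\alpha)$ for which equality holds form a
$\ZZ$-torsor on $\fF$. Let $c_\gamma\in H^1(\fF,\ZZ)$ be its class. Then
$\epsilon(\xi_\gamma)$ is the image of $\pm2\pi\sqrt{-1}\,c_\gamma$ in
$H^1(\fF_{\rm red},\sO)$. The pullback of the torsor to $\sY_0$ is the torsor of
homotopy classes of trivializations of $\det\sE_\gamma$.

A cocharacter $\kappa$ of $T_b$ defines a loop in $T_b$, which we lift to a loop
in $\widetilde T_b$. Apply this loop to a point of $\sY_0$ over $f$. Then
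$\det\sE_\gamma$ becomes a line bundle on $S^1\times\gamma$ of degree
$\pm m_\gamma\langle\kappa,\per_b\gamma\rangle$, and this degree is the value of
$o^*c_\gamma$ on the loop. So the classes $o^*c_\gamma$ span a subspace of
$H^1(\overline\bG,\RR)$ of dimension at least $\rho(b)$. As
$H^1(\overline\bG,\RR)$ injects into $H^1(\overline\bG,\sO)$, we obtain 2).

Finally, the orbit $O$ of $f$ is a quotient group of $\bG$. The map $o^*\epsilon$
factors through $H^1(\overline O,\sO)$ for a smooth compactification
$\overline O$. The dimension of this space is that of the maximal abelian quotient
of $O$, so it is at most $\dim\fF$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:support}]
We first show that the fibre $Z_b\subset\sA^*$ lies in a countable union of affine
subspaces of codimension at least $\rho(b)/2$. Let $\xi\in Z_b$. By base change
and the theorem on formal functions, there are $i$, $m$ and a component $\fF$ as
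in Lemma~\ref{lem:group} with
\[
H:=H^i(\fF,\sG|_\fF\otimes\sL_\xi)\ne0 .
\]
There are countably many $\fF$, so we may fix it. By GAGA, $\sL_\xi$ is algebraic
on $\fF$.

Let $\bG'$ be the identity component of the kernel of the action of $\bG$ on
$H^1(\fF,\sO)$. Since $\bG/\bG'$ is affine, $\bG'$ surjects onto the maximal
abelian quotient of $\bG$, which is the Albanese variety of $\overline\bG$. So
Lemma~\ref{lem:group}~2) holds for $\bG'$ as well, and we replace $\bG$ by $\bG'$.

Now $g^*\sL_\xi\simeq\sL_\xi$ for all $g\in\bG(\CC)$. Let $\Lambda=H^0(\fF,\sO)$,
a finite local algebra, and let $\mathrm{act}:\bG\times\fF\to\fF$ be the action.
By the seesaw principle
$\mathrm{act}^*\sL_\xi\simeq\mathrm{pr}_\fF^*\sL_\xi\otimes\sN$, where $\sN$ is
pulled back from an invertible $\sO_\bG\otimes\Lambda$-module. We have
$\sN\otimes_\Lambda\CC\simeq o^*\sL_\xi$. Taking direct images to $\bG$ and using
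the equivariance of $\sG$, we find
\[
H\otimes_\CC\sO_\bG\simeq H\otimes_\Lambda\sN .
\]
The right side is an iterated extension of $\dim H$ copies of $o^*\sL_\xi$. Taking
determinants shows that $o^*\sL_\xi$ is torsion in $\Pic(\bG)$. The kernel of
$\Pic(\overline\bG)\to\Pic(\bG)$ is finitely generated. Therefore
$o^*\epsilon(\xi)$ lies in a countable subset of $H^1(\overline\bG,\sO)$ which
does not depend on $\xi$. This proves the claim on $Z_b$.

Let $Z'$ be a smooth open subset of $Z$ which maps submersively onto a locally
closed submanifold of $\sA$, say of dimension $k$. By Lemma~\ref{lem:periods} this
submanifold contains a point $b$ with $\rho(b)\ge2k$. Then $\dim Z_b\le N-k$, so
$\dim Z'\le N$.
\end{proof}

\section{Finiteness of coherent cohomology}\label{sec:fin}

Let $\sW$ be the sheaf $\sO^\an_{\sA\times\sA^*}[[\lambda]]$ with the product
\[
f\star g=\sum_I\frac{\lambda^{|I|}}{I!}\,\partial_b^If\;\partial_\xi^Ig .
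\]
So $b$ plays the role of $\lambda\partial_\xi$. We use the following results of
Kashiwara and Schapira \cite{KS12}.
\begin{itemize}
\item[1)] Cohomological completeness with respect to $\lambda$ is preserved by
direct images. A bounded cohomologically complete complex of $\sW$-modules whose
derived reduction modulo $\lambda$ is coherent has coherent cohomology (\S1.5 and
Thm.~1.6.4).
\item[2)] The support of a coherent $\sW[1/\lambda]$-module is coisotropic
(Gabber's theorem, see \S2.3). The module is called {\em holonomic} if its support
is Lagrangian.
\item[3)] If $\sM$ and $\sM'$ are bounded complexes with holonomic cohomology,
then $R\mathcal Hom(\sM',\sM)$ is constructible over $\CC((\lambda))$
(Thm.~7.2.3).
\end{itemize}

Let $\widehat\sG=\varprojlim\,(\sG/\lambda^m\sG)^\an$, a sheaf on $Y_0^\an$, and
let $\fF_0=h^{-1}(0)\subset Y_0$.

\begin{lemma}\label{lem:dq}
The $\CC((\lambda))$-vector space $H^i(\fF_0^\an,\widehat\sG)[1/\lambda]$ is finite
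dimensional.
\end{lemma}

\begin{proof}
Let $\sN$ be the $\lambda$-adic completion of $\mathrm{pr}_Y^*\sG^\an\otimes\sL$,
a sheaf on $Y_0^\an\times\sA^*$. It is cohomologically complete and has no
$\lambda$-torsion. Let $\mathbf e^\alpha$ be the generator of $\sL$ on
$Y^\alpha\times\sA^*$. These generators transform like the expressions
$\exp(\langle\xi,h^\alpha\rangle/\lambda)$. For $f\in\sW$ put
\[
f\cdot(s\,\mathbf e^\alpha)=\sum_I\frac{\lambda^{|I|}}{I!}\,
(\partial_b^If)(h^\alpha,\xi)\,(\partial_\xi^Is)\,\mathbf e^\alpha .
\]
If $f$ is polynomial in $b$, this is the action of the differential operator
$f(\lambda\partial_\xi,\xi)$. So for such $f$ the formula is independent of
$\alpha$ and compatible with $\star$. These identities can be checked in complete
local rings, hence they hold for all $f$ by continuity. Thus $\sN$ is a module over
$(h\times1)^{-1}\sW$, and
\[
\sM=R(h\times1)_*\sN
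\]
is a bounded cohomologically complete complex of $\sW$-modules. Its reduction
modulo $\lambda$ is $R(h\times1)_*(\sG_0\otimes\sL)$. By 1), $\sM$ is coherent and
supported in $Z$. By 2) and Proposition~\ref{prop:support}, $\sM[1/\lambda]$ is
holonomic.

Apply 3) to $\sM'=(\sW/\sum_j\sW\xi_j)[1/\lambda]$. Up to a shift,
$R\mathcal Hom(\sM',\sM[1/\lambda])$ is the Koszul complex of $\xi_1,\dots,\xi_N$
on $\sM[1/\lambda]$. As $\sL$ is trivial for $\xi=0$, this complex is
$(Rh_*\widehat\sG)[1/\lambda]$, placed on $\sA\times\{0\}$. Since $h$ is proper,
its stalk at $0$ computes the groups in the lemma.
\end{proof}

\begin{proposition}\label{prop:fin}
The space $H^i(\sS,\sV)^{\GL_r}$ is finite dimensional.
\end{proposition}

\begin{proof}
The group $H=H^i(Y,\sG)$ is a graded $\CC[\lambda]$-module, where $\lambda$ and the
coordinates of $\sA$ have positive weights. We have
$H[1/\lambda]=H^i(\sS,\sV)^{\GL_r}\otimes\CC[\lambda^{\pm1}]$, so we have to show
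that $H$ has finite rank. Let $J\subset\sO_Y$ be the ideal of $\fF_0$, and let $H'$
be the intersection of the kernels of the maps $H\to H^i(Y,\sG/J^m\sG)$. By GAGA
these maps factor through $H^i(\fF_0^\an,\widehat\sG)$.

By Lemma~\ref{lem:dq}, any sufficiently large finite set of homogeneous elements
of $H$ satisfies a non-trivial relation over $\CC[[\lambda]]$ in
$H^i(\fF_0^\an,\widehat\sG)$. Each homogeneous component of this relation holds in
all the graded modules $H^i(Y,\sG/J^m\sG)$. So $H/H'$ has finite rank.

We claim that a homogeneous element $u\in H'$ is divisible by every power
$\lambda^k$. Put $\sG'=\sG/\lambda^k\sG$. The image of $u$ in $H^i(Y,\sG')$ comes
from $H^i(Y,J^m\sG')$ for all $m$. Filter $J^m\sG'$ by its intersections with the
$\lambda^a\sG'$. As $m$ varies, each graded piece runs through a good
$\mathfrak m_0$-filtration of $\sG_0$, by the Artin--Rees lemma. By
\cite[3.3.1]{EGAIII} the sum over $m$ of their cohomology groups is finitely
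generated over $\bigoplus_m\mathfrak m_0^m$. So the lowest weight in
$H^i(Y,J^m\sG')$ tends to infinity with $m$. Hence $u$ maps to $0$ in
$H^i(Y,\sG')$, as claimed.

It follows that $H'[1/\lambda]$ is generated by the images of elements of $H$ of
weight $0$. These images come from $H^i(Y\smallsetminus\fF_0,\sG)^{\Gm}$, which is
the cohomology of a coherent sheaf on the proper scheme
$(Y\smallsetminus\fF_0)/\Gm$. So $H'$ has finite rank as well.
\end{proof}

\section{Bi-algebraic subsets and jumping loci}\label{sec:jump}

For the moment $X$ has any dimension. For a complex $\sQ$ of quasi-coherent
$\sD$-modules on $X^n$ put
\[
\Phi(\sQ)=R\mathrm{pr}_{R_\dR*}\,\mathrm{DR}_{X^n}(\sQ\otimes\sE^{\boxtimes n}),
\]
a quasi-coherent complex on $R_\dR$. The functor $\Phi$ commutes with colimits and
with base change. If $\sQ$ is bounded and coherent, then $\Phi(\sQ)$ is perfect, as
one checks on induced modules. If $\sQ$ is holonomic, its analytic de Rham complex
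$\sF$ is constructible, and by GAGA the fibre of $\Phi(\sQ)$ at a local system $L$
is $R\Gamma(X^n,\sF\otimes L^{\boxtimes n})$. By the Riemann--Hilbert equivalence,
all objects and morphisms of $D^b_c(X^n,\CC)$ arise in this way. For these facts on
$\sD$-modules we refer to \cite{HTT08}.

In particular $\Sigma^i(\sF,j)$ is closed in $M_\dR$. It is closed in $M_B$, since
a triangulation computes the same cohomology by a perfect complex on $R_B$. This
proves that 2) implies 1) in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:indhol}
Let $W$ be a smooth complex variety and $\sP$ a bounded complex of quasi-coherent
$\sD_W$-modules. Assume that $\sP\otimes^L_{\sO}k(w)$ has finite dimensional
cohomology for every point $w$ of the scheme $W$. Then $\sP$ is a filtered homotopy
colimit of bounded holonomic complexes.
\end{lemma}

\begin{proof}
Holonomic complexes are compact in the derived $\infty$-category of $\sD$-modules.
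So their filtered colimits form a full subcategory which is closed under shifts,
cones and direct sums. The filtration of $\sP$ by codimension of support is finite.
By Kashiwara's equivalence its graded pieces are direct sums, over points $w$, of
the complexes $\colim_U i_{U+}i_U^!\sP$, where $i_U:U\to W$ runs through the smooth
affine dense open subsets of the closure of $w$. The generic fibre of a cohomology
sheaf of $i_U^!\sP$ is a finite dimensional $k(w)$-vector space with a connection.
It spreads out to an integrable connection $\sN$ on some $U$. So our complex is a
finite iterated extension of shifts of complexes $\colim_Ui_{U+}(\sN|_U)$, and each
$i_{U+}(\sN|_U)$ is holonomic.
\end{proof}

Now let $X$ be a curve of genus $g\geq 1$ and $n=r^2(2g-2)+1$. Let
$S\subset M_\dR$ be an irreducible closed set which has the finiteness property of
Theorem~\ref{thm:finite}. Consider the complex of $\sD$-modules
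\[
\sP=R\mathrm{pr}_{X^n*}\big((\sE^\vee)^{\boxtimes n}|_{\sS\times X^n}\big).
\]
It is the direct sum of its isotypic components under $\GL_r$. Every irreducible
representation of $\GL_r$ is a summand of a tensor product of copies of
$\sE_{x_0}$ and its dual. So each isotypic component has finite dimensional fibres
at all closed points of $X^n$. The same holds at the other points. Indeed, all data
descend to a countable subfield $k_0\subset\CC$, the dimension of the fibre depends
only on the image of the point in $X^n_{k_0}$, and every point of $X^n_{k_0}$ is
the image of a closed point. By Lemma~\ref{lem:indhol} we can write
\[
\sP=\colim_i\sQ_i
\]
as a filtered colimit of bounded holonomic complexes.

The symmetric group $\mathfrak S_n$ acts on $\Phi(\sP)$ through the natural
isomorphisms $w^*\sP\simeq\sP$ and $\Phi(w^*\sQ)\simeq\Phi(\sQ)$ for
$w\in\mathfrak S_n$. Let $e=\frac1{n!}\sum_w w$. Let $R^\irr\subset R_\dR$ be the
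locus of irreducible connections. We denote derived fibres by a subscript.

\begin{lemma}\label{lem:orth}
A point $y$ of the scheme $R^\irr$ lies in $\sS$ if and only if $e\ne0$ on
$H^*(\Phi(\sP)_y)$.
\end{lemma}

\begin{proof}
Let $k$ be an algebraic closure of $k(y)$ and let $E$ be the connection over $k$
given by $y$. Consider the perfect complex
$\sK=R\Gamma_\dR(X,\mathcal Hom(\sE,E))$ on $\sS_k$. By the K\"unneth formula
$\Phi(\sP)_y\otimes k=R\Gamma(\sS_k,\sK^{\otimes n})$, and the image of $e$ is
$R\Gamma(\sS_k,\Sym^n\sK)$.

At a geometric point $E'\not\simeq E$ the fibre of $\sK$ has no $H^0$ and no $H^2$,
since $E$ is irreducible of the same rank as $E'$. So it is a vector space of
dimension $r^2(2g-2)<n$ in degree $1$, and its $n$-th graded symmetric power is
zero. At a point $E'\simeq E$ we have $H^0\neq0$, so the symmetric power is not
zero. Thus the support of $\Sym^n\sK$ is empty if $y\notin\sS$. If $y\in\sS$, it is
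the orbit of $E$, which is closed and affine. A non-zero bounded coherent complex
with affine support has non-zero cohomology.
\end{proof}

\begin{proposition}\label{prop:comp}
The set $S$ is an irreducible component of a jumping locus $\Sigma^0(\sF,j)$ with
$\sF\in D^b_c(X^n,\CC)$.
\end{proposition}

\begin{proof}
Let $\eta$ be the generic point of $\sS$. For a bounded holonomic complex $\sQ$
consider the closed set
\[
J(\sQ)=\{y\in\Spec\sO_{R^\irr,\eta}\mid
\dim H^0(\Phi(\sQ)_y)=\dim H^0(\Phi(\sQ)_\eta)\}.
\]
By semicontinuity $J(\sQ\oplus\sQ')=J(\sQ)\cap J(\sQ')$. So there is a smallest
such set $J$, and we have to show $J=\{\eta\}$.

Otherwise there are a discrete valuation ring $O$ and a map $\Spec O\to J$ which
sends the closed point to $\eta$ and the generic point outside $\sS$. For every
holonomic $\sQ$ the perfect complex $\Phi(\sQ)\otimes^LO$ has the same Betti
numbers at both points, so its cohomology is free. Passing to the colimit, the
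cohomology of $\Phi(\sP)\otimes^LO$ is torsion free, and so is that of its summand
cut out by $e$. By Lemma~\ref{lem:orth} this summand vanishes at the generic point.
So it is zero. This contradicts Lemma~\ref{lem:orth} at $\eta$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:finite}]
For a curve of genus $g\geq1$, bi-algebraicity implies finiteness by
Proposition~\ref{prop:fin}. Finiteness implies condition 2) of
Theorem~\ref{thm:main} by Proposition~\ref{prop:comp}, and we have seen that 2)
implies bi-algebraicity. If $X$ is a point or $\mathbb P^1$, there is nothing to
prove.

If $\dim X\ge2$, choose a smooth curve $X'\subset X$ of positive genus such that
$\pi_1(X')\to\pi_1(X)$ is surjective. Restriction is a closed embedding
$M_B(X)\to M_B(X')$, and it is algebraic on the de Rham side. So it sends
bi-algebraic sets to bi-algebraic sets. If $S$ is a component of $\Sigma^i(\sF,j)$
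in $M_B(X')$, then it is a component of the jumping locus in $M_B(X)$ of the direct
image of $\sF$ to $X^n$.
\end{proof}

For the Galois action we need an exact description of $S$. Let $X$ again have any
dimension. A family $u$ of morphisms $u_w:w^*\sF\to\sF'$ in $D^b_c(X^n,\CC)$,
indexed by $w\in\mathfrak S_n$, induces maps
\[
u_L=\sum_wu_w\circ w^*:\ H^*(X^n,\sF\otimes L^{\boxtimes n})\to
H^*(X^n,\sF'\otimes L^{\boxtimes n}).
\]
Put $S(u)=\{L\in M_B\mid u_L\ne0\}$. This set is constructible on both sides, since
on both sides $u_L$ is induced by a map of perfect complexes.

\begin{proposition}\label{prop:exact}
Every irreducible bi-algebraic set is of the form $S(u)$.
\end{proposition}

\begin{proof}
As above we may assume that $X$ is a curve of genus $g\geq1$. Fix $i$. As $\sQ_i$
is compact, the maps $w^*\sQ_i\to w^*\sP\simeq\sP$ factor through some $\sQ_j$, and
then compatibly through all later ones. This gives maps
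$e_{ij}:\Phi(\sQ_i)\to\Phi(\sQ_j)$ lifting $e$. Let $C_{ij}\subset R^\irr$ be the
constructible set of points at which $e_{ij}$ is zero on the cohomology of the
fibres. It grows with $j$. By Lemma~\ref{lem:orth},
\[
R^\irr\smallsetminus\sS=\bigcap_i\bigcup_jC_{ij}.
\]
The constructible topology is compact. So for each $i$ there is $j(i)$ with
$R^\irr\smallsetminus\sS\subset C_{i,j(i)}$, and $R^\irr\smallsetminus\sS$ is the
intersection of finitely many $C_{i,j(i)}$. Take the direct sum of the
corresponding families of morphisms, and pass to de Rham complexes.
\end{proof}

\section{Application to Galois actions}\label{sec:galois}

We first show that a bi-algebraic set cannot be deformed while one of its points
stays fixed.

\begin{lemma}\label{lem:even}
An irreducible bi-algebraic set has even dimension.
\end{lemma}

\begin{proof}
We may assume that $X$ is a curve of genus $g\geq 1$, and we use
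Data~\ref{data:S}. Let $d=\dim S$. Then $Y_0$ is non-empty of pure dimension $d$.
Let $k=\dim h(Y_0)$. We show $d=2k$. Over a very general point $b$ of a
$k$-dimensional component of $h(Y_0)$ the fibre has dimension $d-k$, and
$\rho(b)\ge2k$ by Lemma~\ref{lem:periods}. So $d-k\ge k$ by Lemma~\ref{lem:group}.

Compose $h$ with a finite surjection $h(Y_0)\to\CC^k$, and extend the result to a
continuous map $f:Y(\CC)\to\CC^k$. Let $\Omega$ be a relatively compact open
neighbourhood of $Y_0\cap f^{-1}(0)$. Over a small polydisc $\Delta$ around $0$ the
map $(f,\lambda):\Omega\to\CC^{k+1}$ is proper. Let $c$ be an ample class on $Y$. In
Borel--Moore homology the direct image of $c^{d-k}\cap[Y]$ is a multiple
$\delta[\Delta]$. Intersecting with $\lambda=0$, we see that $\delta$ is the degree
of a general fibre of $Y_0\to\CC^k$, so $\delta>0$. Intersecting with another value
of $\lambda$, we see that $c^{d-k}\neq0$ on the fibre $Y_1$ over $1$. But $Y_1$ is
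homeomorphic to an affine variety of dimension $d$, namely the closure of $S$ in
the character variety. So it has no cohomology above degree $d$, and $2(d-k)\le d$.
\end{proof}

\begin{proposition}\label{prop:count}
A point $L_0\in M_B$ lies on only countably many irreducible bi-algebraic sets.
\end{proposition}

\begin{proof}
Let $k_0\subset\CC$ be a countable algebraically closed field over which $M_B$,
$M_\dR$, the point $L_0$ on both sides, and the isomorphism of the complete local
rings at $L_0$ are defined. We show that an irreducible bi-algebraic set
$S\ni L_0$ is defined over $k_0$ in $M_B$. Suppose that it is not.

Spread out $S\subset M_B$ and $S\subset M_\dR$ to two flat families with
geometrically irreducible fibres over an irreducible affine $k_0$-variety $\Theta$.
At a complex point of $\Theta$ which is generic over $k_0$, the pair of fibres is
conjugate to the original pair under $\Aut(\CC/k_0)$. So the two fibres have the
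same formal germ at $L_0$. Being irreducible analytic sets, they coincide.

Choose two such points with different fibres, and an irreducible curve
$\Theta'\subset\Theta_\CC$ through them. All but countably many points of $\Theta'$
are generic over $k_0$. The union of the fibres over these points is analytically
dense in the images of both families over $\Theta'$. Its closure is therefore
irreducible, bi-algebraic and of dimension $\dim S+1$. This contradicts
Lemma~\ref{lem:even}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
Write $S=S(u)$. Constructible complexes and their morphisms are described by finite
diagrams, by means of a triangulation. So $\sF$, $\sF'$ and $u$ descend to a
finitely generated ring $A\subset\CC$. We enlarge $A$ so that some point of $S$ is
a representation over $A$. If $\iota(A)\subset\ZZp$, then $S_\iota\ne\varnothing$,
and $\iota(A)$ lies in the ring of integers of a finite extension of $\QQ_p$. By
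\cite[6.1]{BBD82}, $\iota u$ is then a family of morphisms of \'etale complexes on
$X^n_\CC$.

We endow $M_B(\CC)$ with the $p$-adic topology given by $\iota$. The set
$(M_B)_\iota$ is open, being the image under an open map of the set of irreducible
representations in $\GL_r(\ZZp)$. On the latter set $G$ acts by isometries for the
uniform metric, with continuous orbit maps. So $G$ acts on $(M_B)_\iota$ by
homeomorphisms, with continuous orbit maps.

Lift $\sigma\in G$ to $\Aut(\CC/F)$. Conjugating the \'etale complexes gives a
family $u^\sigma$ with $\sigma(S_\iota)=S(u^\sigma)_\iota$. Let $S^\sigma$ be the
Zariski closure of $S(u^\sigma)$. It is bi-algebraic. The constructible set
$S(u^\sigma)$ is $p$-adically dense in $S^\sigma$, and $\sigma(S_\iota)$ is closed
in the open set $(M_B)_\iota$. Hence $(S^\sigma)_\iota=\sigma(S_\iota)$. This
proves 1).

Let $L_0\in S_\iota$ be arithmetic, with stabilizer $G_0$. For $\sigma\in G_0$ the
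$p$-adic germ of $\sigma(S_\iota)$ at $L_0$ is determined by the components of
$S^\sigma$ through $L_0$. By Proposition~\ref{prop:count} there are only countably
many possibilities. So the stabilizer $G_1\subset G_0$ of the germ of $S_\iota$ has
countable index in $G$. If $\sigma\in G_1$, then $S^\sigma$ contains a $p$-adic
neighbourhood of $L_0$ in $S$. As $S$ is irreducible, $S\subset S^\sigma$, so
$S_\iota\subset\sigma(S_\iota)$. The same holds for $\sigma^{-1}$, so $G_1$
stabilizes $S_\iota$. The stabilizer of $S_\iota$ is thus a closed subgroup of
countable index. By Baire's theorem it is open. This proves 2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
Let $L_0\in S$ be of geometric origin. It is defined over the algebraic integers,
and it is arithmetic for every $\iota$. Let $\Aut(\CC/\overline\QQ)$ act on the
coefficients. It sends $S=S(u)$ to closed irreducible sets of the same form which
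contain $L_0$. These are bi-algebraic, so by Proposition~\ref{prop:count} the orbit
of $S$ is countable. Hence $S$ is defined over $\overline\QQ$.

Spread out $u$ over a $\overline\QQ$-variety. The condition $S(u)=S$ is
constructible on this variety and holds at the generic point, so it holds at a
closed point. Thus in Theorem~\ref{thm:galois} we can take for $A$ a finitely
generated subring of a number field. Then $\iota(A)\subset\ZZp$ for all but
finitely many $p$ and all $\iota$.
\end{proof}

\section{Some remarks}\label{sec:rmks}

By Proposition~\ref{prop:exact}, the class of bi-algebraic subsets of $M_B$ is
stable under the action of $\Aut(\CC)$ on the coefficients. So it makes sense to
call a closed subset of the moduli space over $\QQp$ bi-algebraic without choosing
$\iota$.

The third part of \cite[Question~9.1]{EK20} asks whether a Galois stable
irreducible closed set with a $p$-adic integral point is bi-algebraic. We have not
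settled this. Theorem~\ref{thm:main} shows that it is equivalent to the assertion
that such a set is a component of a jumping locus. This is a statement in the style
of the Tate conjecture, and it suggests the form of an analog in higher rank of the
main theorem of \cite{EK20}. In rank one the corresponding step of \cite{EK20}
rests on Faltings' theorem.

In rank one, the complex which defines a torsion translate of a motivic subtorus
can be chosen of geometric origin. Our construction leaves the analogous question
open.

\begin{question}
Let $S$ be an irreducible bi-algebraic set which contains a local system of
geometric origin. Can the complex $\sF$ in Theorem~\ref{thm:main} be chosen with
simple perverse constituents of geometric origin?
\end{question}

\end{document}
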